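\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{A Quantum Framework for White-Box Robust Streaming Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A streaming algorithm is \emph{white-box robust} if it stays correct when each update is chosen by an adversary that knows its entire memory and all of its past randomness. For classical algorithms this is very expensive. Estimating the number of distinct elements or the second frequency moment then takes $\Omega(n)$ bits, whereas $\polylog n$ bits suffice against a \emph{black-box} adversary, which sees only the outputs.

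We show that with quantum memory the two adversaries are equivalent, for every streaming problem. Any classical black-box robust algorithm that uses $s$ bits on streams of length $m$ can be made white-box robust with $s+O(\log(ms))$ qubits. A quantum one can be made white-box robust with $2s+O(\log(ms))$ qubits. The adversary is computationally unbounded, and it knows every coin, every measurement outcome, and the exact pure state of the memory at all times. As a result, $F_p$-estimation for $p\le 2$ and entropy estimation have white-box robust algorithms in polylogarithmic space, even with deletions. This is an unconditional exponential quantum advantage. For distinct elements, $\Theta(\log n)$ qubits are necessary and sufficient. The main tool is an eraser that lets an algorithm forget a bit in public without revealing the bits that it keeps.
\end{abstract}

\section{Introduction}

A streaming algorithm answers questions about a long sequence of updates while storing only a small summary of it. For most basic statistics the summary must be randomized, and the usual analysis is \emph{static}: it assumes that the stream does not depend on the random choices of the algorithm. This assumption fails when the source of the updates can observe the algorithm and react.

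Ben-Eliezer, Jayaram, Woodruff and Yogev \cite{BJWY} gave generic methods for protecting a static algorithm from an adversary that observes its outputs. Their bounds were sharpened in \cite{HKMMS,WZ}, and algorithms that also handle arbitrary deletions were found recently \cite{GLWYZa,GLWYZb,GLLMWYZ}. All of these methods rely on secrecy. The algorithm holds a random seed, and it limits what the outputs reveal about that seed. They give no protection once the memory is visible. This paper is about that stronger adversary.

\paragraph{The White-Box Setting.}
The white-box model of Ajtai et al.~\cite{ABJ} is a game of $m$ rounds. In each round:
\begin{enumerate}
\item \textsc{Adversary} picks an update, using everything that it has seen so far.
\item \textsc{StreamingAlgorithm} processes the update, with fresh randomness if it wishes, and publishes an answer.
\item \textsc{Adversary} is told the answer, all random events of the round, and the new state of the memory.
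\end{enumerate}
The adversary wins if any answer is wrong. The black-box game of \cite{BJWY} is the same, except that only the answer is shown in the third step.

We study this game when the memory may contain qubits. The random events now include all measurement outcomes. A qubit can leave the memory only by being measured, so nothing is discarded unseen. The memory is therefore always in a pure state, and the adversary knows every amplitude of this state. It can prepare copies, try any future stream on them, and compute the exact distribution of the answers. This is the notion of full information that Ben-Or and Hassidim \cite{BH} use for quantum distributed protocols. With no qubits it is the model of \cite{ABJ}.

\paragraph{Streaming algorithms in the white-box setting.}
Some problems have efficient classical white-box algorithms, often under cryptographic assumptions \cite{ABJ,FW,FJW}. However, against an unbounded adversary, estimating the frequency moment $F_p$ for any $p\ne1$ takes $\Omega(n)$ bits, even without deletions \cite{ABJ}. This is as bad as the deterministic bound \cite{AMS}, and it rules out any efficient generic transformation among classical algorithms. It suggests a negative answer to the following question.
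\begin{quote}
\begin{center}
\emph{Can a small-space algorithm withstand an adaptive adversary\\ when its state is public?}
\end{center}
\end{quote}
We show that with quantum memory the answer is positive whenever it is positive for a hidden state.

\subsection{Our Results}

\paragraph{A generic transformation.}
Our main theorem applies to all streaming problems. These include search problems, streams with deletions, and problems that depend on the order of the updates.

\begin{theorem}[Black-box to white-box; see Theorems \ref{thm:classical} and \ref{thm:quantum}]\label{thm:main}
Let $A$ be an algorithm with space $s$ and error $\delta_0$ against black-box adversaries on streams of length $m$. For every $\delta\in(0,1)$ there is a quantum algorithm with error $\delta_0+\delta$ against white-box adversaries that uses
\begin{itemize}
\item $s+\lceil\log(ms/\delta^2)\rceil$ qubits, if $A$ is classical;
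\item $2s+2\lceil\log(ms/\delta)\rceil$ qubits, if $A$ is quantum.
\end{itemize}
\end{theorem}

A white-box robust algorithm is also black-box robust. So the two quantum space complexities agree up to a factor of two and an additive logarithm. The transformation is also efficient: if $A$ is given by a classical circuit, the number of gates grows by a logarithmic factor.

Static classical algorithms can now be made white-box robust by first applying any of the known black-box frameworks. Static quantum algorithms need an extra step, since reading a quantum sketch disturbs it. We extend sketch switching \cite{BJWY} to cover them. The bound depends on the flip number, which counts the substantial changes of the estimated quantity.

\begin{theorem}[Static to white-box; see Theorem \ref{thm:switch}]
Suppose that a function with flip number $\lambda$ can be $(1\pm\eps/20)$-approximated at the end of any fixed stream with $s$ qubits. Then it can be $(1\pm\eps)$-approximated at all times against a white-box adversary, with error $\delta$, in space $O(\lambda s\log^3(m/\delta))$.
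\end{theorem}

\paragraph{Frequency moments and other problems.}
Table \ref{tab:results} lists consequences of Theorem \ref{thm:main}. To our knowledge, these are the first exponential quantum space advantages for frequency moments.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Problem}&\textbf{Stream}&\textbf{Classical}&\textbf{Quantum}\\\hline\hline
Distinct elements, constant $\eps$&insertion-only&$\Omega(n)$&$\Theta(\log n)$\\\hline
$F_2$&turnstile&$\Omega(n)$&$\eps^{-2}\polylog n$\\\hline
$F_p$, $0\le p<2$&turnstile&$\Omega(n)$&$\poly(1/\eps,\log n)$\\\hline
$F_p$, $p>2$&insertion-only&$\Omega(n)$&$n^{1-2/p}\,\poly(1/\eps,\log n)$\\\hline
Entropy&turnstile&$\Omega(n)$&$\poly(1/\eps,\log n)$\\\hline
Connectivity, $n$ vertices&turnstile&$\Omega(n^2)$&$n\polylog n$\\\hline
\end{tabular}
\caption{Space against an unbounded white-box adversary, for $m=\poly(n)$. The last column is new. The lower bounds are for a small constant $\eps$. The classical bound for $F_p$ is due to \cite{ABJ}; Section \ref{sec:lower} has proofs of all the lower bounds.}
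\label{tab:results}
\end{table}

\begin{theorem}[Distinct elements; see Theorems \ref{thm:apps} and \ref{thm:lower}]
Fix $\eps<1/8$ and let $n\le m\le\poly(n)$. The number of distinct elements in an insertion-only stream can be $(1\pm\eps)$-approximated against a white-box adversary, with error $1/10$, using $O(\log n)$ qubits. Conversely, every such algorithm with $c$ bits and $q$ qubits has $c+2^q=\Omega(n)$.
\end{theorem}

\paragraph{Tampering.}
As in the classical game, the adversary knows the memory but does not act on it. In particular, it does not measure the algorithm's own qubits, which would change their state. This restriction can be partly lifted.

\begin{theorem}[Tampering; see Theorem \ref{thm:tamper}]
With a constant factor more space, Theorem \ref{thm:main} holds even if the adversary may also measure and overwrite a constant fraction of the qubits after every round.
\end{theorem}

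\paragraph{The technique.}
The starting point, which goes back to \cite{BH}, is to hold every coin in superposition instead of tossing it. An adversary that knows the resulting state knows only a distribution over the seeds. The difficulty is that a small-space algorithm must \emph{forget}. Keeping all old coins and overwritten values takes space proportional to $m$, and removing them means measuring them in public.

Such a measurement can be very revealing. Suppose that the algorithm holds a random seed bit $v$, and a junk bit that is zero if $v=0$ and random if $v=1$. The state is $(\ket0\ket0+\ket1\ket+)/\sqrt2$. Measuring the junk in the standard basis exposes $v$ with probability $1/4$. So does measuring it in the Hadamard basis. Nor can the algorithm tailor the measurement to the state, because the state depends on past updates that it no longer remembers.

We add one register of $k$ qubits, the \emph{reservoir}. To forget a bit, we use it to control a random signed permutation of the reservoir, and then measure it in the Hadamard basis. The outcome is almost uniform for each value of the remaining memory, whatever the reservoir contained. So the reservoir never has to be cleaned, and it can absorb about $2^k$ erasures.

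\subsection{Other Previous Work}

The closest earlier results concern Byzantine agreement. Ben-Or and Hassidim \cite{BH} used superposition to defeat a full-information adversary. Li, Sun and Zhu \cite{LSZ} made this a general reduction from private-channel protocols, provided that the protocol never erases its memory. A streaming algorithm cannot meet that condition. Yakary{\i}lmaz \cite{Yak} showed that verifiers with a small public quantum register can implement certain private-coin proof systems. Replacing a shared seed by a superposition is also the idea behind quantum fingerprinting \cite{BCWW}.

Our eraser combines two known ideas. The first is measurement-based uncomputation (see \cite{KSS}), which removes a bit by a Hadamard-basis measurement when that bit is a function of the rest of the memory. The second is decoupling by random measurements, as in state merging \cite{HOW}. Relatedly, Fidkowski, Haah and Hastings \cite{FHH} showed that random measurements take exponentially long to purify a mixed state. The gentle test in Section \ref{sec:switch} is a variant of the threshold search of B\u{a}descu and O'Donnell \cite{BO}.

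On static streams, exponential quantum space advantages are known for several other problems \cite{LeGall,KPV,BDJ}. Montanaro \cite{Mon} obtained polynomial improvements for frequency moments using several passes.

\subsection{Open Questions}

Our algorithms need quantum memory that stays coherent along the stream, and they improve no classical bound. Also, the space $s$ in Theorem \ref{thm:main} must include all stored randomness, so the theorem does not cover a secret random oracle that is provided for free. We have not shown that the additive $\log m$ or the factor of two is necessary. Can either be removed?

\section{Preliminaries}

Logarithms are in base two. A \emph{streaming problem} has finite sets of updates and answers, and a prefix-closed family of legal streams of length at most $m\ge 2$. Each legal stream has a set of correct answers. Adversaries produce only legal streams. The \emph{transcript} is the sequence of updates and answers. An algorithm has \emph{error} $\delta$ against a class of adversaries if each of them causes a wrong answer with probability at most $\delta$. \emph{Space} means the memory kept between rounds.

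In the applications, an update $(i,\Delta)$ adds the integer $\Delta$ to coordinate $i$ of a vector $f\in\mathbb Z^n$, and $f^{(t)}$ is the vector after $t$ updates. The stream is \emph{insertion-only} if $\Delta>0$ always, and \emph{turnstile} in general. There we assume $m,|\Delta|\le\poly(n)$. We put $F_p=\sum_{i:f_i\neq0}|f_i|^p$, so $F_0$ is the number of distinct elements. The entropy of $f$ is that of the distribution $|f_i|/F_1$. We write $(1\pm\eps)b$ for the interval $[(1-\eps)b,(1+\eps)b]$.

\subsection{Algorithms and Adversaries}

A \emph{classical algorithm} with space $s\ge1$ holds $v\in\{0,1\}^s$, initially zero. On update $u$ in round $t$, it draws its new memory $v'$ and its answer $o$ from a distribution $\Pi_t(v',o\mid v,u)$.

A \emph{quantum algorithm} with space $c+q$ holds $c$ bits and $q$ qubits, initially zero. Within a round it may toss coins, add qubits in state $\ket0$, apply unitaries, and measure qubits in the standard basis, all under classical control. A qubit is removed only after it is measured. This does not restrict the input-output behavior, since discarding a qubit is the same as measuring it and ignoring the result.

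\begin{definition}[Adversaries]
The \emph{record} of a run is the list of all updates, coins, measurement outcomes and answers so far. A \emph{white-box adversary} chooses each update as an arbitrary randomized function of the record. A \emph{black-box adversary} chooses it as an arbitrary randomized function of the transcript.
\end{definition}

The record determines the classical memory and the pure state of the qubits at every past moment. Hence this is the adversary described in the introduction. We define its strategy in some legal way also on records of probability zero.

\subsection{Roadmap}
Section \ref{sec:tools} presents the eraser and the generic transformations. Section \ref{sec:apps} applies them. Section \ref{sec:lower} proves the lower bounds, and Section \ref{sec:tamper} treats tampering.

\section{Tools for White-Box Robustness}\label{sec:tools}

\subsection{The Eraser}

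The reservoir is a register $R$ of $k$ qubits. For $a,b\in\{0,1\}^k$, let $Q_{a,b}$ be the Pauli operator on $R$ given by
\[
Q_{a,b}\ket j=(-1)^{b\cdot j}\ket{j\oplus a}.
\]
It acts as the identity on all other registers.

\begin{algorithm}[ht]
Draw $a,b\in\{0,1\}^k$ uniformly at random\\
Apply $Q_{a,b}$ to $R$, controlled by the qubit $x$\\
Apply a Hadamard gate to $x$, measure it with outcome $z$, and remove it
\caption{$\textsc{Erase}(x)$}
\end{algorithm}

The triple $(a,b,z)$ enters the record. If the state before the call is $\ket0_x\psi_0+\ket1_x\psi_1$, then the unnormalized state after outcome $z$ is
\begin{equation}\label{eq:erase}
\frac{\psi_0+(-1)^zQ_{a,b}\psi_1}{\sqrt2}.
\end{equation}
Any leakage comes from interference between the two terms. The next lemma shows that they are nearly orthogonal.

\begin{lemma}\label{lem:pauli}
Let $\phi,\chi$ be any vectors in the joint space of $R$ and some other register. Then
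\[
\E_{a,b}\,|\langle\phi,Q_{a,b}\chi\rangle|^2\le2^{-k}\|\phi\|^2\|\chi\|^2 .
\]
\end{lemma}
\begin{proof}
Write $\phi=\sum_j\phi(j)\otimes\ket j_R$, and likewise for $\chi$. Then
\[
\langle\phi,Q_{a,b}\chi\rangle=\sum_j(-1)^{b\cdot j}\langle\phi(j\oplus a),\chi(j)\rangle .
\]
By Parseval's identity, the average over $b$ of its squared modulus is $\sum_j|\langle\phi(j\oplus a),\chi(j)\rangle|^2$. This is at most $\sum_j\|\phi(j\oplus a)\|^2\|\chi(j)\|^2$, whose average over $a$ is $2^{-k}\|\phi\|^2\|\chi\|^2$.
\end{proof}

\subsection{The Open Execution Technique}

We first isolate the moments at which a classical algorithm forgets. A \emph{program} holds a bit string $w$, its \emph{configuration}, which starts at a fixed value. It performs a bounded number of steps, each selected as a function of the updates and output bits so far. There are three kinds.
\begin{itemize}
\item A \emph{reversible step} replaces $w$ by a possibly longer string $w'$ drawn from a distribution $\Pi(w'\mid w)$. Different strings $w$ must give disjoint supports. Examples are appending a coin, appending a function of $w$, and permuting the bits.
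\item An \emph{output step} publishes the first bit of $w$ and deletes it.
\item A \emph{forgetting step} deletes the first bit of $w$ without publishing it.
\end{itemize}

The \emph{open execution} of the program is the following quantum algorithm. It keeps one qubit for each bit of $w$, together with a reservoir that starts in $\ket{0^k}$. For a reversible step it applies the map $\ket w\mapsto\sum_{w'}\sqrt{\Pi(w'\mid w)}\,\ket{w'}$, which is an isometry because the supports are disjoint. For an output step it measures the first qubit. For a forgetting step it calls \textsc{Erase} on the first qubit.

\begin{lemma}[Open Execution]\label{lem:open}
Suppose that a program makes at most $N$ forgetting steps in every run. For every white-box adversary against its open execution, there is a black-box adversary against the program such that the two transcripts are within total variation distance $\sqrt{N/2^{k+1}}$.
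\end{lemma}

The idea is to reproduce the quantum record exactly by a classical process. This process runs the original program and leaks one slightly biased bit at each forgetting step. The bias may depend on the whole configuration, but Lemma \ref{lem:pauli} bounds it for each configuration separately. This is why the size of the reservoir does not depend on the size of the configuration.

\begin{proof}
Fix the white-box adversary. Given the record so far, the state of the open execution is a unit vector
\[
\sum_w\ket w\otimes\phi_w ,
\]
where the reservoir vectors $\phi_w$ are determined by the record. Before a forgetting step, for each string $y$ with $\|\phi_{0y}\|^2+\|\phi_{1y}\|^2>0$, define
\[
\beta_y(a,b)=\frac{2\operatorname{Re}\langle\phi_{0y},Q_{a,b}\phi_{1y}\rangle}{\|\phi_{0y}\|^2+\|\phi_{1y}\|^2}\in[-1,1].
\]
Lemma \ref{lem:pauli} and the inequality $4\xi\zeta\le(\xi+\zeta)^2$ give
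\begin{equation}\label{eq:bias}
\E_{a,b}\,\beta_y(a,b)^2\le2^{-k}.
\end{equation}

We define two classical processes. Both run the program itself against the given adversary. At each forgetting step, both draw fresh uniform $a,b$ and add a triple $(a,b,z)$ to the record. In the \emph{ideal process}, $z$ is a fresh uniform bit. In the \emph{leaky process}, the value $z$ has probability $(1+(-1)^z\beta_y(a,b))/2$. Here $y$ is the actual configuration after the deletion, and $\beta_y$ is computed from the record.

We claim that after every step:
\begin{enumerate}
\item the record has the same distribution in the leaky process as in the open execution;
\item given the record, the leaky process has configuration $w$ with probability $\|\phi_w\|^2$.
\end{enumerate}
The second item also ensures that $\beta_y$ is defined whenever it is used.

Both items hold initially. A move of the adversary preserves them, since it depends only on the record. A reversible step replaces the reservoir vectors by $\sqrt{\Pi(w'\mid w)}\,\phi_w$, where $w$ is the unique predecessor of $w'$. Their squared norms are the new classical probabilities. In an output step, the classical probability of publishing $o$ and keeping $y$ is $\|\phi_{oy}\|^2$, and the unnormalized quantum state after outcome $o$ is $\sum_y\ket y\otimes\phi_{oy}$. So both items are preserved.

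Now consider a forgetting step, and condition on the record and on $a,b$. The leaky process keeps $y$ and announces $z$ with probability
\[
\bigl(\|\phi_{0y}\|^2+\|\phi_{1y}\|^2\bigr)\,\frac{1+(-1)^z\beta_y(a,b)}2
=\left\|\frac{\phi_{0y}+(-1)^zQ_{a,b}\phi_{1y}}{\sqrt2}\right\|^2 .
\]
By \eqref{eq:erase}, the vector on the right is the coefficient of $\ket y$ in the unnormalized quantum state after outcome $z$. Summing over $y$ gives the first item, and normalizing gives the second. This proves the claim.

Next we compare the two classical processes, including their entire sequences of configurations. Their transition rules differ only in the choice of $z$. The relative entropy of a bit with probabilities $(1\pm\beta)/2$ from a uniform bit is at most $\beta^2$ nats. Each pair $a,b$ is independent of the past, so \eqref{eq:bias} applies after conditioning on any history. By the chain rule, the relative entropy of the leaky process from the ideal process is at most $N2^{-k}$. By Pinsker's inequality, their total variation distance is at most $\sqrt{N/2^{k+1}}$.

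Finally, in the ideal process every triple $(a,b,z)$ is fresh and uniform, and the transcript determines where the triples appear. A black-box adversary can therefore generate them by itself and run the white-box strategy on the resulting record. Its transcript is distributed as in the ideal process.
\end{proof}

\begin{theorem}[Classical algorithms]\label{thm:classical}
Let $A$ be a classical algorithm with space $s$ and error $\delta_0$ against black-box adversaries. For every $\delta\in(0,1)$ there is a quantum algorithm with $s+\lceil\log(ms/\delta^2)\rceil$ qubits and error $\delta_0+\delta$ against white-box adversaries.

Suppose moreover that each round of $A$ is a straight-line program of $T$ bit operations on $W$ bits, workspace included. Put $k=\lceil\log(mT/\delta^2)\rceil$. Then the same error is achieved with $O(Tk)$ elementary gates per round and $W+k+O(1)$ qubits, workspace included.
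\end{theorem}
\begin{proof}
Write a round of $A$ as a program. It appends a sample $(v',o)$ from $\Pi_t(\cdot\mid v,u)$ to $v$, which is a reversible step. It then outputs the bits of $o$ and forgets the $s$ bits of $v$. Apply Lemma \ref{lem:open} with $N=ms$ and $k=\lceil\log(ms/\delta^2)\rceil$. The transcript determines whether some answer is wrong, so the error grows by at most $\delta$.

For the second statement, a bit operation either outputs a cell or overwrites a cell. The new value is a coin, a bit of the update, or the NAND of two cells. To overwrite, compute the new value into a fresh bit, swap it with the cell, and forget the old value. To output, copy the cell into a fresh bit and output the copy. In the open execution, each operation takes $O(1)$ Hadamard, NOT, CNOT and Toffoli gates and at most one call to \textsc{Erase}. That call takes $O(k)$ gates, and it can draw the bits of $a$ and $b$ as they are needed. Apply Lemma \ref{lem:open} with $N=mT$.
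\end{proof}

\subsection{Opening a Quantum Algorithm}

A quantum algorithm may use interference, so preserving the distribution of its configuration is not enough. We must preserve its whole density matrix. The same eraser does this with a larger reservoir.

\begin{theorem}[Quantum algorithms]\label{thm:quantum}
Let $A$ be a quantum algorithm with space $s$ and error $\delta_0$ against black-box adversaries. For every $\delta\in(0,1)$ there is a quantum algorithm with $2s+2\lceil\log(ms/\delta)\rceil$ qubits and error $\delta_0+\delta$ against white-box adversaries.
\end{theorem}
\begin{proof}
Regard the memory of $A$ as a register $V$ of $s$ qubits. Fix a round and an update, and average over everything that is not part of the answer. Each answer $o$ then corresponds to a completely positive map on $V$. This map has at most $4^s$ Kraus operators $K_{o,j}$, and $\sum_{o,j}K_{o,j}^\dagger K_{o,j}=I$. The new algorithm applies the isometry
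\[
\psi\longmapsto\sum_{o,j}\ket o\otimes\ket j_G\otimes K_{o,j}\psi ,
\]
measures and publishes $o$, and calls \textsc{Erase} on each of the $2s$ qubits of $G$. Its reservoir has $k=s+2\lceil\log(ms/\delta)\rceil$ qubits. There are at most $N=2ms$ erasures.

Fix a white-box adversary. In the hybrid $H_i$, the first $i$ erasures are carried out. Each later one is replaced by tracing out the qubit and adding a uniform triple $(a,b,z)$ to the record. Then $H_N$ is the real game. As in Lemma \ref{lem:open}, $H_0$ is a game between $A$ and a black-box adversary.

The hybrids $H_{i-1}$ and $H_i$ agree until the $i$-th erasure. Condition on the record at that point, and let the state be $\ket0_x\psi_0+\ket1_x\psi_1$, where $x$ is the qubit to be erased. After this erasure, neither hybrid uses $R$ or the rest of the current register $G$ again. So it suffices to compare the joint states of $(a,b,z)$ and $V$.

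Let $\rho$ be the reduced state of $V$ before the erasure, and fix $a,b$. In $H_{i-1}$, the unnormalized state of $V$ for outcome $z$ is $\rho/2$. In $H_i$, by \eqref{eq:erase} and because $Q_{a,b}$ acts only on $R$, it is
\[
\frac{\rho+(-1)^z(M+M^\dagger)}2,\qquad\text{where } M=\tr_{G,R}\bigl(Q_{a,b}\ket{\psi_1}\bra{\psi_0}\bigr).
\]
Thus the trace distance for this $a,b$ is $\frac12\|M+M^\dagger\|_1\le\|M\|_1\le2^{s/2}\|M\|_F$.

Write $\psi_e=\sum_v\ket v_V\otimes\psi_{e,v}$ for $e\in\{0,1\}$. The entries of $M$ are $M_{v,v'}=\langle\psi_{0,v'},Q_{a,b}\psi_{1,v}\rangle$. Applying Lemma \ref{lem:pauli} to each entry gives
\[
\E_{a,b}\|M\|_F^2\le2^{-k}\|\psi_0\|^2\|\psi_1\|^2\le2^{-k-2}.
\]
Hence the transcripts of $H_{i-1}$ and $H_i$ are within distance $\frac12\,2^{(s-k)/2}$. Summing over $i$ gives at most $ms\,2^{(s-k)/2}\le\delta$.
\end{proof}

\subsection{The Quantum Sketch Switching Technique}\label{sec:switch}

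We now start from static algorithms. When the correct answer is unique, nothing further is needed.

\begin{corollary}\label{cor:unique}
Suppose that each legal stream has exactly one correct answer. Let $A$ be a classical algorithm with space $s$ whose answers on any fixed stream are all correct with probability $1-\delta$. Then there is a quantum algorithm with $s+O(\log(ms/\delta))$ qubits and error $2\delta$ against white-box adversaries.
\end{corollary}
\begin{proof}
Fix the coins of a black-box adversary. Until the first wrong answer, it plays the fixed stream that it would play against correct answers. So $A$ has black-box error at most $\delta$, and Theorem \ref{thm:classical} applies.
\end{proof}

For approximation problems we use the flip number of \cite{BJWY}. Let $g\ge0$ be a function of the frequency vector, and write $g_t=g(f^{(t)})$. The \emph{flip number} $\lambda_{\eps,m}(g)$ is the largest $\ell$ for which some legal stream has times $0\le t_1<\dots<t_\ell\le m$ with $g_{t_{j-1}}\notin(1\pm\eps)g_{t_j}$ for all $j\ge2$.

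\begin{theorem}[Quantum Sketch Switching]\label{thm:switch}
Let $\eps,\delta\in(0,1/2)$ and $\lambda=\lambda_{\eps/60,m}(g)$. Let $B$ be a quantum algorithm with space $s$ that processes updates without answering. Suppose that after any fixed legal stream, a read-out measurement returns an $O(s)$-bit value $Y$ that lies in $(1\pm\eps/20)g$ with probability at least $2/3$. Then $g$ can be $(1\pm\eps)$-approximated in every round against white-box adversaries, with error $\delta$, in space $O(\lambda s\log^3(m/\delta))$.
\end{theorem}

Classical sketch switching reads the active sketch in every round to see whether the published value is out of date. Here repeated reading could destroy the sketch. Following the idea of threshold search \cite{BO}, we use a soft test on $r$ copies instead. Put
\[
\theta=\frac1{4\sqrt r},\qquad h(x)=\min\{1,e^{\theta(x-r/2)}\}.
\]

\begin{lemma}\label{lem:detector}
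Let $r\ge13$, let $\psi$ be a unit vector, and let $\Lambda_1,\dots,\Lambda_T$ be orthogonal projectors with $p_t=\|\Lambda_t\psi\|^2$. Let $S_t$ be the sum of the operators $\Lambda_t$ on the $r$ factors of $\Psi=\psi^{\otimes r}$. Put $D_t=I-h(S_t)$ and $\pi=\|D_T\cdots D_1\Psi\|^2$.
\begin{enumerate}
\item If $p_t\le1/3$ for all $t$, then $\pi\ge1-3Te^{-\sqrt r/24}$.
\item If $p_T\ge2/3$, then $\pi\le1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the state $\Psi$, the observable $S_t$ has the binomial distribution with parameters $r$ and $p_t$. All expectations refer to this distribution. Note that $0\preceq D_t\preceq I$.

For the first item, Hoeffding's lemma gives
\[
\|h(S_t)\Psi\|^2\le\E\,e^{2\theta(S_t-r/2)}\le e^{-\theta r/3+\theta^2r/2}=e^{-\sqrt r/12+1/32}.
\]
By telescoping, $\|D_T\cdots D_1\Psi-\Psi\|\le\sum_t\|h(S_t)\Psi\|$. Hence $\pi\ge1-2e^{1/64}Te^{-\sqrt r/24}$.

For the second item, $\ln h(S_t)$ is a function of $r$ independent bits, and each bit changes it by at most $\theta$. The bounded-differences estimate for its moment generating function, followed by Jensen's inequality, gives
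\[
\E\,h(S_t)^2\le e^{\theta^2r/2}\,e^{2\E\ln h(S_t)}\le e^{1/32}\bigl(\E\,h(S_t)\bigr)^2 .
\]
Let $\mu_t=1-\E\,h(S_t)$. Since $e^{1/32}-1<1/25$, we get $\|(D_t-\mu_t)\Psi\|\le(1-\mu_t)/5$. Now
\[
D_T\cdots D_1\Psi-\mu_1\cdots\mu_T\Psi=\sum_{t=1}^T\mu_1\cdots\mu_{t-1}\,D_T\cdots D_{t+1}(D_t-\mu_t)\Psi .
\]
The right side has norm at most $\frac15\sum_t\mu_1\cdots\mu_{t-1}(1-\mu_t)\le\frac15$. Also $\mu_T\le\Pr[S_T<r/2]\le e^{-r/18}\le1/2$. Therefore $\pi\le(1/2+1/5)^2<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:switch}]
By Theorem \ref{thm:quantum}, it suffices to achieve error $\delta/2$ against black-box adversaries, and we may take the adversary to be deterministic. Let $\gamma=\eps/20$, $L=\lceil\log(6\lambda/\delta)\rceil$, and $r=\lceil C\log^2(m/\delta)\rceil$ for a large constant $C$.

\emph{The algorithm.} There are $\lambda$ phases. Each phase owns $L$ \emph{detectors} and one \emph{estimator}, and each of these consists of $r$ copies of $B$. All copies process all updates from the beginning of the stream. The algorithm holds a value $y$, initially $g_0$.

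After each update, it tests every detector of the current phase as follows. With one fresh ancilla qubit per copy, represent the read-out event $y\notin(1\pm\eps/2)Y$ by a projector. Let $S$ be the sum of these projectors over the $r$ copies, and let $D=I-h(S)$. Apply the measurement with Kraus operators $D$ (``quiet'') and $\sqrt{I-D^2}$ (``alarm''), and discard the ancillas. If any detector raises an alarm, read out the estimator of the phase, set $y$ to the median value, and start the next phase. Then publish $y$. The space is $O(\lambda Lrs)$, which is within the claimed bound because $\lambda\le m+1$.

\emph{One phase.} Condition on the transcript and the alarm times up to the start $\tau$ of a phase, and suppose that $y\in(1\pm\gamma)g_\tau$. The copies of this phase have not influenced anything so far. Until the next alarm the published value is constant, so the adversary continues along a fixed stream.

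On this stream, call $t>\tau$ \emph{near} if $g_\tau\in(1\pm\gamma)g_t$, and \emph{far} if $y\notin(1\pm\eps)g_t$. Suppose that $Y\in(1\pm\gamma)g_t$. At a near time $y\in(1\pm4\gamma)Y$, and at a far time $y\notin(1\pm\eps/2)Y$. So for an undisturbed copy, the tested event has probability at most $1/3$ at near times and at least $2/3$ at far times.

For the analysis, include all ancillas and discarded qubits in the state of a copy. The updates then become unitaries, and we conjugate each tested projector back to the initial time. The probability that a detector stays quiet up to a given time is now exactly the quantity $\pi$ of Lemma \ref{lem:detector}. Call the phase \emph{good} if:
\begin{itemize}
\item no alarm occurs before the first time that is not near;
\item an alarm occurs no later than the first far time, if there is one;
\item if the alarm occurs at time $t$, the new value of $y$ lies in $(1\pm\gamma)g_t$.
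\end{itemize}
On the fixed stream, the detectors and the estimator are mutually independent. By Lemma \ref{lem:detector}, and by Hoeffding's inequality for the median, the phase fails to be good with probability at most
\[
3Lme^{-\sqrt r/24}+2^{-L}+e^{-r/18}\le\frac{\delta}{2\lambda}.
\]

\emph{All phases.} With probability $1-\delta/2$, all phases that are reached are good, and then all published values are correct. It remains to check that the phases do not run out.

We build a sequence of times as in the definition of $\lambda_{\gamma/3,m}(g)=\lambda$, starting with time $0$. Suppose that a good phase starts at $\tau$ and ends in an alarm. Then it contains a time $t$ with $g_\tau\notin(1\pm\gamma)g_t$, so the intervals $(1\pm\gamma/3)g_\tau$ and $(1\pm\gamma/3)g_t$ are disjoint. The value of $g$ at the last time of our sequence lies outside one of them. We can therefore append $\tau$ or $t$; if the last time is $\tau$ itself, we append $t$. Hence there are at most $\lambda-1$ alarms.
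\end{proof}

\section{Frequency Moments, Entropy and Connectivity}\label{sec:apps}

We use the following classical algorithms. Throughout, $p$ is a constant.

\begin{lemma}\label{lem:known}
There are classical algorithms with error at most $1/20$ against black-box adversaries for the following tasks.
\begin{enumerate}
\item \cite{BJWY} A $(1\pm\eps)$-approximation of $F_0$ on insertion-only streams, in space
\[
O\left(\frac{\log\eps^{-1}}{\eps}\left(\frac{\log\eps^{-1}+\log\log n}{\eps^2}+\log n\right)\right).
\]
\item \cite{BJWY} A $(1\pm\eps)$-approximation of $F_p$ for $p>2$ on insertion-only streams, in space $n^{1-2/p}\,\poly(1/\eps,\log n)$.
\item \cite{GLLMWYZ} A $(1\pm\eps)$-approximation of $F_2$ on turnstile streams, in space $\eps^{-2}\polylog n$.
\item \cite{GLWYZb} A $(1\pm\eps)$-approximation of $F_p$ for $0\le p\le2$, and an additive $\eps$-approximation of the entropy, on turnstile streams, in space $\poly(1/\eps,\log n)$.
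\end{enumerate}
\end{lemma}

In the \emph{connectivity} problem, the coordinates of $f$ are the pairs of $n$ vertices. The algorithm must decide whether the pairs with nonzero frequency form a connected graph. Frequencies may be negative.

\begin{theorem}\label{thm:apps}
Each task in Lemma \ref{lem:known} has a quantum algorithm with error $1/10$ against white-box adversaries and the same asymptotic space bound, now in qubits. Connectivity on turnstile streams has such an algorithm with $n\polylog n$ qubits.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:classical} with $\delta=1/20$. The additional $O(\log n+\log s)$ qubits are absorbed by each bound.

For connectivity, take the sketch of Ahn, Guha and McGregor \cite{AGM}, with the $\ell_0$-samplers for integer vectors of \cite{JST}. It uses $n\polylog n$ bits, and it answers correctly after any fixed stream with probability $1-1/(20m)$. Take a union bound over the rounds and apply Corollary \ref{cor:unique}.
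\end{proof}

\section{Lower Bounds}\label{sec:lower}

The classical lower bound of \cite{ABJ} rests on the observation that a white-box adversary can choose the end of the stream after seeing the memory. We extend it to a few qubits by a packing argument. Call a set $\mathcal X$ of legal streams of equal length \emph{separated} if, for all distinct $x,x'\in\mathcal X$, there is a suffix $y$ such that $xy$ and $x'y$ are legal and have no correct answer in common.

\begin{lemma}\label{lem:packing}
Let $\mathcal X$ be separated. An algorithm with $c$ bits, $q$ qubits and error $1/10$ against white-box adversaries satisfies $c+2^{q+2}\ge\log|\mathcal X|$.
\end{lemma}
\begin{proof}
Consider the adversary that plays $x\in\mathcal X$, looks at the memory, and then plays the suffix whose last answer is most likely to be wrong. It wins with probability at most $1/10$. So some memory state $(v_x,\psi_x)$, with $v_x\in\{0,1\}^c$ and $\psi_x$ a unit vector, gives a correct last answer with probability at least $9/10$ on \emph{every} legal suffix of $x$.

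Suppose that $v_x=v_{x'}$ for some $x\ne x'$. Running the algorithm on the separating suffix distinguishes $\psi_x$ from $\psi_{x'}$ with advantage $4/5$. Trace distance is at most Euclidean distance, so $\|\psi_x-\psi_{x'}\|\ge4/5$. By comparing volumes, a set of unit vectors in $\mathbb R^d$ with pairwise distances at least $4/5$ has size at most $(7/2)^d\le4^d$. Here $d=2^{q+1}$. Therefore $|\mathcal X|\le2^c\cdot2^{2^{q+2}}$.
\end{proof}

\begin{theorem}\label{thm:lower}
Consider an algorithm with $c$ bits, $q$ qubits and error $1/10$ against white-box adversaries, with $m\ge n$. Then $c+2^q=\Omega(n)$ for each of the following tasks:
\begin{itemize}
\item $(1\pm\eps)$-approximation of $F_p$ on insertion-only streams, for $p\ne1$ and $\eps<\frac{|2^p-2|}{4\max\{2^p,2\}}$;
\item additive $\eps$-approximation of the entropy on insertion-only streams, for $\eps<1/4$;
\item $(1\pm\eps)$-approximation of $F_p$ on turnstile streams, for any $p\ge0$ and $\eps<1$.
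\end{itemize}
For connectivity on turnstile streams with $m\ge2n^2$, we have $c+2^q=\Omega(n^2)$.
\end{theorem}
\begin{proof}
As in \cite{AMS}, take $2^{\Omega(n)}$ subsets of $[n]$ of size $w=\lfloor n/4\rfloor$ whose pairwise intersections have size at most $w/2$. Let $\mathcal X$ consist of the streams that insert one of these sets. For distinct sets $x,x'$, put $i=|x\cap x'|\le w/2$, and let the suffix insert $x$.

The two values of $F_p$ are $2^pw$ and $2^pi+2(w-i)$. They differ by at least $|2^p-2|w/2$, and each is at most $\max\{2^p,2\}w$. The two entropies are $\log w$ and $\log w+(w-i)/w$, which differ by at least $1/2$. In the turnstile case, let the suffix delete $x$ instead, so that one value of $F_p$ is zero and the other is positive. In each case $\mathcal X$ is separated, and Lemma \ref{lem:packing} applies.

For connectivity, let $\mathcal X$ consist of the $2^{\Omega(n^2)}$ graphs with exactly $\lfloor\binom n2/2\rfloor$ edges. Given distinct $x,x'$, pick an edge in $x'\setminus x$ and an endpoint $v$ of it. The suffix subtracts $x$, and then adds $2$ to each edge of a path through all vertices other than $v$. Starting from $x$, this leaves $v$ isolated. Starting from $x'$, it gives a connected graph. So $\mathcal X$ is separated.
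\end{proof}

Setting $q=0$ gives the classical column of Table \ref{tab:results}. For distinct elements, an algorithm with $o(n)$ classical bits needs $\log n-O(1)$ qubits. For constant $\eps$, this matches Theorem \ref{thm:apps} up to a constant factor.

\section{Robustness Against Tampering}\label{sec:tamper}

An \emph{$\eta$-tampering adversary} is a white-box adversary with a private quantum register. After each round it chooses at most an $\eta$ fraction of the algorithm's qubits, and applies an arbitrary quantum operation to these qubits and its own register. It may choose different qubits in different rounds.

\begin{theorem}\label{thm:tamper}
There is a constant $\eta>0$ such that Theorem \ref{thm:main} holds against $\eta$-tampering adversaries, with $O(s+\log(m/\delta))$ qubits.
\end{theorem}
\begin{proof}
The algorithm of Theorem \ref{thm:main} keeps only qubits between rounds, say $q$ of them. By \cite{CS}, there is an absolute constant $\eta>0$ and a stabilizer code that encodes $q$ qubits into $O(q)$ qubits and corrects any error on an $\eta$ fraction of them. Encode the memory at the end of each round. At the start of the next round, measure the syndrome in public, correct, and decode.

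Let $\bar\psi$ be the encoded state. After purification, we may assume that the adversary holds a pure state $\chi$ and applies an isometry. Expand this isometry as $\sum_PP\otimes B_P$, where $P$ ranges over the Pauli operators on the chosen qubits. Each such $P$ is correctable. So it has a definite syndrome, and the correction maps $P\bar\psi$ to $\omega_P\bar\psi$, for a phase $\omega_P$ that does not depend on $\bar\psi$. After syndrome $\sigma$ is observed and corrected, the unnormalized joint state is
\[
\bar\psi\otimes\sum_{P\text{ with syndrome }\sigma}\omega_PB_P\chi .
\]
Thus the memory is restored exactly. Moreover, the joint state of $\sigma$ and the adversary's register is the one it would obtain by attacking and correcting a codeword of its own. Decoding returns the extra qubits to $\ket0$, so removing them reveals nothing. An ordinary white-box adversary is computationally unbounded and can simulate this private experiment. Hence tampering does not increase the error.
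\end{proof}

\end{document}
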